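\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\CC{{\mathbb C}}
\newcommand\FF{{\mathbb F}}
\newcommand\HH{{\mathbb H}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cC{{\cal C}}
\newcommand\cK{{\cal K}}
\newcommand\cL{{\cal L}}
\newcommand\cM{{\cal M}}
\newcommand\cN{{\cal N}}
\newcommand\cO{{\cal O}}
\newcommand\cR{{\cal R}}
\newcommand\lra{\longrightarrow}
\newcommand\wt{\widetilde}
\newcommand\DB{\underline{\Omega}^0}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{clm}[thm]{Claim}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
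\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{Fundamental groups of Lagrangian fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every fiber of a Lagrangian fibration of a projective hyperk\"ahler manifold has free abelian fundamental group. There is no restriction on the dimension, on the deformation type, or on the singularities of the fiber. It follows that the local vanishing cycles span a primitive sublattice at every point of the base. This condition involves only the integral monodromy of the smooth fibers, and it obstructs the existence of a smooth symplectic compactification. We apply it to two sources of candidates for new hyperk\"ahler manifolds. Prym systems on general Enriques and del Pezzo double covers have no hyperk\"ahler compactification, and neither do their torsors. Among the covers of Beauville-Mukai systems defined by even sets on general nodal $K3$ surfaces, only the one which gives O'Grady's sixfold has one.

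\bigskip\noindent
\emph{2020 MSC numbers:} 14J42, 14D06, 14F35, 53D20.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

By a \emph{hyperk\"ahler manifold} we mean a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of a symplectic form. The known deformation classes are Beauville's two series~\cite{beau} and O'Grady's examples in dimensions $10$ and $6$~\cite{og10,og6}. O'Grady's memoir~\cite{ogmod} begins with this list, and then studies one family in it by means of a projective model. To decide whether the list is complete one needs a model which is available on an unknown manifold as well.

Lagrangian fibrations now provide such a model. By the recent proofs of the SYZ conjecture~\cite{em,oai1}, a hyperk\"ahler manifold with $b_2\ge 5$ deforms to one with a Lagrangian fibration, and the base is a projective space~\cite{hwang,oai2}. This has already given the sharp bound for $b_2$ in high dimension~\cite{betti}. However, many singular symplectic varieties carry Lagrangian fibrations too. If the singularities are terminal they lie over a subset of codimension at least $2$ of the base, so the classification of general singular fibers by Hwang and Oguiso~\cite{ho} does not detect them. One would like to know what smoothness of the total space says about the deeper fibers and their monodromy. The present paper gives an answer in degree one.

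\begin{dfn}
A \emph{Lagrangian fibration} is a projective flat morphism $f\colon X\to B$ with connected fibers between complex manifolds, where $X$ carries a holomorphic symplectic form $\sigma$ and the general fiber is Lagrangian. It has \emph{no multiple divisors} if, for every prime divisor $D\subset B$, the coefficients of $f^{*}D$ have greatest common divisor $1$.
\end{dfn}

The smooth fibers are abelian varieties, and flatness is in fact automatic~\cite{matsequi}. If $X$ is a hyperk\"ahler manifold then $f$ has no multiple divisors, by a theorem of Kamenova and Verbitsky~\cite{kv}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $f\colon X\to B$ be a Lagrangian fibration with no multiple divisors, for example a Lagrangian fibration of a projective hyperk\"ahler manifold. Then $\pi_1(X_b)$ is a free abelian group for every $b\in B$.
\end{thm}

For elliptic surfaces this can be read off Kodaira's list, where the groups are $\ZZ^2$, $\ZZ$ and $0$. No such list exists in higher dimension, and the theorem covers reducible and non-reduced fibers in any codimension. That $\pi_1(X_b)$ is abelian is standard. The content of the theorem is the absence of torsion.

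The theorem can be restated in terms of monodromy. Let $U$ be a small ball around $b$, and let $D\subset U$ be a hypersurface outside which $f$ is smooth. Put $\Lambda:=H_1(X_t;\ZZ)$ for some $t\in U\setminus D$. A \emph{meridian} is a loop in $U\setminus D$ which approaches a smooth point of $D$, goes once around $D$, and returns by the same path. Let
\begin{equation}\label{van}
V_b:=\sum_{T}\ \Lambda\cap (T-1)\Lambda_{\QQ},
\end{equation}
where $T$ runs through the monodromy operators of all meridians. Each summand is primitive by definition, but there is no formal reason for the sum to be primitive.

\begin{crl}\label{crl:van}
Under the hypotheses of Theorem~\ref{thm:main} we have $\pi_1(X_b)=\Lambda/V_b$. In particular $V_b$ is a primitive sublattice of $\Lambda$ for every $b\in B$.
\end{crl}

The additive group $T^{*}_bB$ acts on the fiber $X_b$ by Hamiltonian flows. Let $\tau_{\alpha}$ be the automorphism defined by $\alpha\in T^{*}_bB$. The classical description of the dual of an abelian variety extends to all fibers.

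\begin{crl}\label{crl:pic}
Keep the hypotheses of Theorem~\ref{thm:main} and let $L$ be a relatively ample line bundle. Every numerically trivial line bundle on the scheme $X_b$ is isomorphic to $\tau_{\alpha}^{*}L\otimes L^{-1}$ for some $\alpha\in T^{*}_bB$. In particular $\Pic^{\tau}(X_b)=\Pic^0(X_b)$.
\end{crl}

For compactified Jacobians of reduced curves with planar singularities, statements of this kind belong to the autoduality theorems of~\cite{egk,arinkin,mrv}. The relative Picard scheme of an integrable system was studied in~\cite{af}.

The lattice $V_b$ depends only on the local system $\Lambda$. Thus Corollary~\ref{crl:van} rules out simultaneously all compactifications of all torsors under a given abelian scheme. We give two applications.

The first concerns Prym varieties. Let $S$ be a $K3$ surface with an anti-symplectic involution $\iota$, and let $\rho\colon S\to W$ be the quotient map. We call an irreducible curve $Z\subset W$ \emph{inert} if $\rho^{*}Z$ is reduced and irreducible. Let $H$ be a very ample divisor on $W$. The Prym varieties of the covers $\rho^{-1}C\to C$, for general $C\in|H|$, form an integrable system. Compactifications of such systems were studied in the search for new symplectic varieties in~\cite{mt,asf,matteini,ss,bcgpsv}. There singular points are found by a local analysis of moduli spaces of sheaves, for specific compactifications.

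\begin{thm}\label{thm:prym}
Suppose that the smooth curves in $|H|$ have positive genus, and that some curve in $|H|$ has two distinct inert components. Then no projective hyperk\"ahler manifold has a Lagrangian fibration over $|H|$ whose generic fiber is a torsor under the generic Prym variety.

The second hypothesis follows from the first if $\iota$ acts trivially on $\Pic(S)$ and $W$ is an Enriques or a del Pezzo surface.
\end{thm}

If the curves in $|H|$ are rational, the Prym varieties are Jacobians and one gets a Beauville-Mukai system.

The second application concerns the construction of~\cite{og6}. Let $S\subset\PP^n$ be a linearly normal $K3$ surface whose singular points are nodes, and let $S^{\circ}$ be its smooth locus. The group $\cK:=H^1(S^{\circ};\ZZ/2)$ is the group of even sets of nodes. For a subgroup $\cK'\subset\cK$ and a smooth hyperplane section $C$ let
\begin{equation}\label{lambdak}
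\Lambda(\cK'):=\{\gamma\in H_1(C;\ZZ)\mid \text{$w(\gamma)=0$ for all $w\in\cK'$}\}.
\end{equation}
These lattices define an abelian scheme isogenous to the relative Jacobian. O'Grady's sixfold compactifies the one obtained from a Kummer quartic and $\cK'=\cK$, see Remark~\ref{rmk:ogsix}. One may ask whether other choices give new manifolds.

\begin{thm}\label{thm:nodal}
Suppose that the divisor class group $\Cl(S)$ has rank one and that $\cK'\neq 0$. Suppose that $\Lambda(\cK')$ is the homology local system of a Lagrangian fibration $X\to(\PP^n)^{\vee}$ of a projective hyperk\"ahler manifold. Then $n=3$, the surface $S$ is a Kummer quartic, and $\cK'=\cK$.
\end{thm}

The hypothesis on $\Cl(S)$ holds for the very general member of each equisingular family.

These results fall short of a classification of hyperk\"ahler manifolds. Corollary~\ref{crl:van} is a necessary condition for smoothness, and we do not classify the local systems which satisfy it. Nor do we address the questions on the period map raised in~\cite{ogmod}.

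Let us describe the proof of Theorem~\ref{thm:main}. If $b_1(X_b)=0$ we adapt the familiar proof that a Fano manifold has no \'etale covers; see~\cite{takayama} for another local version of it. The structure sheaf of $X_b$ has Euler characteristic $0$ and is of no use, but the Du~Bois complex has Euler characteristic $1$. This is done in Section~\ref{sec:prelim}. If $b_1(X_b)>0$ then both Euler characteristics vanish. In Section~\ref{sec:red} we remove the first cohomology by a K\"ahler reduction of an infinite cover of $X$, and we show that torsion in $\pi_1$ would survive the reduction. For the toric part of $X_b$ this reverses Mumford's construction of degenerations~\cite{mumford}. The abelian part is removed after taking a product with an auxiliary abelian variety. The corollaries are proved in Section~\ref{sec:cor} and the applications in Section~\ref{sec:appl}.

\vskip 3mm\noindent
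{\bf Notation and conventions:} We work with complex analytic spaces and the classical topology. Fibers carry their scheme structure. An \emph{orbifold} is a complex space with quotient singularities, and its fundamental group is that of the underlying topological space. A \emph{character} is a homomorphism to $\CC^{\times}$ or to $\QQ/\ZZ$. For a lattice $M$ we write $M_{\QQ}$, $M_{\RR}$, $M_{\CC}$ for its extensions of scalars.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local monodromy}\label{subsec:setup}

Let $f\colon X\to B$ be a Lagrangian fibration with no multiple divisors, and let $n:=\dim B$. We replace $B$ by a ball centered at the point under consideration, which we call $0$. We take the ball so small that $X_0\hookrightarrow X$ is a homotopy equivalence and $\pi_1(B\setminus D)$ is the local fundamental group. We will shrink it further when convenient.

Let $\pi:=\pi_1(X)$ and $\Lambda:=H_1(X_t;\ZZ)$, and let $G$ be the monodromy group of $\Lambda$. It is generated by meridians. A relatively ample line bundle defines a $G$-invariant non-degenerate alternating form $E$ on $\Lambda$. We let
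\begin{equation*}
I:=\Lambda^G,\qquad I_0:=\{\gamma\in I\mid E(\gamma,I)=0\}.
\end{equation*}

\begin{lmm}\label{lmm:basic}
The following hold:
\begin{enumerate}
\item[(1)] The map $\Lambda\to\pi$ is surjective.
\item[(2)] For $\gamma\in I$ the linear form $E(\gamma,\cdot)$ is the restriction of a unique class $\xi_{\gamma}\in H^1(X;\ZZ)$. The map $\gamma\mapsto\xi_{\gamma}$ induces an isomorphism $I_{\QQ}\cong H^1(X;\QQ)$.
\item[(3)] If $\gamma\in I_0$ then $\xi_{\gamma}\in W_0H^1(X_0;\QQ)$.
\end{enumerate}
\end{lmm}

\begin{proof}
The image of $\Lambda$ in $\pi$ is normal, and the cokernel is a quotient of $\pi_1(B\setminus D)$. If the pull-back of a branch of $D$ has a component of multiplicity $m$, then the $m$-th power of a meridian of that branch is trivial in the cokernel. The multiplicities are coprime, so~(1) holds.

Item~(2) follows from~(1) and the local invariant cycle theorem~\cite{saito}, which says that $H^1(X;\QQ)\to H^1(X_t;\QQ)^G$ is surjective.

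To prove~(3), restrict $f$ to a disc which meets $D$ at most in $0$. The specialization map $H^1(X_0)\to H^1_{\lim}$ is an injective morphism of mixed Hodge structures with image in $W_1$. On $H^1_{\lim}$ we have $W_0=W_1^{\perp}$, and $E$ polarizes $W_1/W_0$. A polarization is non-degenerate on every sub-Hodge structure. Hence the radical of the form induced on $H^1(X_0)$ is $W_0H^1(X_0)$.
\end{proof}

\subsection{Higher direct images}

We will use the following results.
\begin{enumerate}
\item[(K)] Let $g\colon Y\to B$ be a surjective projective morphism, where $Y$ is a connected orbifold and $B$ is a manifold. The sheaves $R^ig_{*}\omega_Y$ are torsion-free, and $Rg_{*}\omega_Y\cong\bigoplus_i R^ig_{*}\omega_Y[-i]$. This is due to Koll\'ar~\cite{kollar}; for the analytic case see~\cite{takegoshi,saitokol}. One passes from manifolds to orbifolds by a resolution, since quotient singularities are rational.
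\item[(M)] Let $f\colon X\to B$ be a Lagrangian fibration, possibly with multiple divisors. Contraction of Hamiltonian vector fields with a relatively ample class defines an isomorphism $\Omega^1_B\to R^1f_{*}\cO_X$. Cup product then gives isomorphisms $\Omega^i_B\to R^if_{*}\cO_X$. This is due to Matsushita~\cite{matsushita}; for non-compact $X$ see~\cite{schnell}.
\end{enumerate}

\begin{lmm}\label{lmm:generated}
Let $Z$ be a symplectic orbifold and $C$ a manifold. Let $g\colon Z\to C$ be a projective flat morphism with connected fibers and Lagrangian general fiber. For every $c\in C$ the algebra $H^{*}(Z_c,\cO_{Z_c})$ is generated by $H^1(Z_c,\cO_{Z_c})$.
\end{lmm}

\begin{proof}
The statement is local on $C$. We have $\omega_Z\cong\cO_Z$, so by Grothendieck duality $Rg_{*}\cO_Z$ is self-dual up to a shift. By~(K) it follows that each sheaf ${\cal E}xt^j(R^ig_{*}\cO_Z,\cO_C)$ is a direct summand of a torsion-free sheaf. For $j>0$ it is a torsion sheaf, hence it vanishes. Thus the sheaves $R^ig_{*}\cO_Z$ are locally free, and they commute with base change. It suffices to prove that the map of vector bundles
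\begin{equation}\label{cup}
\textstyle\bigwedge^i R^1g_{*}\cO_Z\lra R^ig_{*}\cO_Z
\end{equation}
is an isomorphism outside a subset of codimension $2$.

In an orbifold chart, a stratum of $Z$ is open in the fixed locus of a finite group of symplectic automorphisms. It is therefore symplectic, and the Hamiltonian vector fields of invariant functions are tangent to it. Functions pulled back from $C$ Poisson-commute, hence so do their restrictions to the stratum. Thus a stratum of codimension $2k$ has image of codimension at least $k$.

It follows that, away from a subset of codimension $2$ in $C$, the singularities of $Z$ are locally products of a Du~Val singularity and a manifold. There the minimal resolution of $Z$ is a Lagrangian fibration with the same direct images, and~\eqref{cup} is an isomorphism by~(M).
\end{proof}

\subsection{Fibers with vanishing first Betti number}

\begin{prp}\label{prp:dubois}
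Let $g\colon Y\to B$ be a projective flat morphism from a connected orbifold with $\omega_Y\cong\cO_Y$ to a manifold, with general fiber an abelian variety. Let $0\in B$, and suppose that
\begin{enumerate}
\item[(a)] the algebra $H^{*}(Y_0,\cO_{Y_0})$ is generated by $H^1(Y_0,\cO_{Y_0})$, and
\item[(b)] $H^1(Y_0;\QQ)=0$.
\end{enumerate}
Then every character of finite order of $\pi_1(Y)$ is trivial on the general fiber.
\end{prp}

\begin{proof}
Let $\eta$ be such a character, and let $L_{\eta}$ be the corresponding torsion line bundle. Let $\DB$ be the Du~Bois complex of the projective variety $(Y_0)_{\rm red}$. It is bounded with coherent cohomology sheaves, and $\HH^i(Y_0,\DB)={\rm Gr}^0_FH^i(Y_0;\CC)$. The natural map
\begin{equation}\label{dubois}
H^i(Y_0,L_{\eta})\lra \HH^i(Y_0,\DB\otimes L_{\eta})
\end{equation}
is surjective~\cite{dubois}. Indeed, for trivial $\eta$ the surjection $H^i(Y_0;\CC)\to{\rm Gr}^0_FH^i(Y_0;\CC)$ factors through it. For general $\eta$ one applies this to the \'etale cyclic cover defined by $\eta$.

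For trivial $\eta$, Map~\eqref{dubois} is a homomorphism of algebras. By~(a) the algebra $\HH^{*}(Y_0,\DB)$ is generated in degree $1$, and by~(b) it vanishes in degree $1$. Hence $\chi(\DB)=1$. Tensoring with a torsion line bundle does not change the Euler characteristic of a coherent sheaf on a projective scheme, and therefore
\begin{equation}\label{chiuno}
\chi(\DB\otimes L_{\eta})=1.
\end{equation}

Now suppose that $\eta$ is non-trivial on the general fiber. Then the sheaves $R^ig_{*}L_{\eta}$ vanish generically. They are torsion-free by~(K), applied to the cyclic cover, so they vanish. Since $g$ is flat we get $H^{*}(Y_0,L_{\eta})=0$. By the surjectivity of~\eqref{dubois} this contradicts~\eqref{chiuno}.
\end{proof}

\section{Removing the invariant cycles}\label{sec:red}

\subsection{The main result of the section}

We keep the notation of Subsection~\ref{subsec:setup}.

\begin{prp}\label{prp:red}
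Suppose that $\pi$ has non-zero torsion. Then there exist a morphism $g\colon Y\to B'$ satisfying the hypotheses of Proposition~\ref{prp:dubois}, and a character of finite order of $\pi_1(Y)$ which is non-trivial on the general fiber.
\end{prp}

The group $\pi$ is a finitely generated abelian group by Lemma~\ref{lmm:basic}. Hence Propositions~\ref{prp:dubois} and~\ref{prp:red} together prove Theorem~\ref{thm:main}.

\subsection{The torus of invariant cycles}

Consider the compact tori $K:=I_{\RR}/I$ and $K_0:=(I_0)_{\RR}/I_0\subset K$, and the complexification $K_{\CC}:=I_{\CC}/I$. After shrinking $B$ we may represent the relatively ample class by a K\"ahler form $\kappa$ on $X$.

\begin{clm}\label{clm:action}
The action of $K_{\CC}$ by translations on the smooth fibers extends to a holomorphic action on $X$. It is Hamiltonian with respect to $\sigma$, and its moment map factors through $B$.
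\end{clm}

\begin{proof}
Let $\gamma\in I$. Integrating $\sigma$ over $\gamma$ gives a closed holomorphic $1$-form $\alpha_{\gamma}$ on $B\setminus D$. By the Arnold-Liouville theorem, the vector field which is $\sigma$-dual to $f^{*}\alpha_{\gamma}$ generates (up to sign) the translations in the direction of $\gamma$.

Represent $\xi_{\gamma}$ by a closed $1$-form $\xi$ on $X$. The current $f_{*}(\sigma\wedge\xi\wedge\kappa^{n-1})$ is closed and of type $(1,0)$, so it is a holomorphic $1$-form on $B$. On a smooth fiber the Poincar\'e dual of $\xi\wedge\kappa^{n-1}$ is a fixed non-zero multiple of $\gamma$. Hence $\alpha_{\gamma}$ extends holomorphically to $B$, where it is exact.

The corresponding vector fields on $X$ commute, and they are complete because $f$ is proper. Their time-one flows are the identity, since this holds on a dense subset.
\end{proof}

By averaging we may assume that $\kappa$ is $K$-invariant. Its class is unchanged, so it is still the curvature form of a hermitian holomorphic line bundle. For $\gamma\in I_{\RR}$ let $v_{\gamma}$ be the associated real vector field on $X$. The $1$-form $\kappa(v_{\gamma},\cdot)$ is closed. Restricting it to a smooth fiber shows that
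\begin{equation}\label{flux}
[\kappa(v_{\gamma},\cdot)]=\xi_{\gamma}.
\end{equation}

\begin{clm}\label{clm:fixed}
Every non-empty $K_0$-invariant closed subvariety of $X_0$ contains a point fixed by $K_0$. In particular $I_0$ maps to zero in $\pi$.
\end{clm}

\begin{proof}
Let $\nu\colon M\to X_0$ be an equivariant resolution of a component of the subvariety. Choose $\gamma\in(I_0)_{\RR}$ generating a dense one-parameter subgroup of $K_0$, and put $v:=v_{\gamma}$.

The group $H^1(M)$ is pure of weight $1$, so $\nu^{*}\xi_{\gamma}=0$ by Item~(3) of Lemma~\ref{lmm:basic}. By~\eqref{flux} we have $\nu^{*}\kappa(v,\cdot)=dh$ for a real function $h$ on $M$. Let $J$ be the complex structure. The vector field $Jv$ lifts to $M$, and the derivative of $h$ along it is $\kappa(v,Jv)$. Therefore $v$ vanishes at the image of any point where $h$ attains its maximum. That image is fixed by $K_0$.

An element of $I_0$ is represented in $\pi$ by any orbit of the corresponding circle, for instance by a constant one.
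\end{proof}

\subsection{The reduction}

The orbits of $K$ are not isotropic for $\kappa$ unless $I=I_0$. We correct this by adding a factor. The form $E$ is non-degenerate on $I/I_0$, so there is an abelian variety $A$ with $H_1(A;\ZZ)=I/I_0$ which is polarized by $-E$. Let
\begin{equation*}
f'\colon X':=X\times T^{*}A\lra B':=B\times H^0(A,\Omega^1_A).
\end{equation*}
This is a Lagrangian fibration with central fiber $X_0\times A$. We have
\begin{equation*}
\pi':=\pi_1(X')=\pi\oplus I/I_0,\qquad \Lambda':=H_1(X'_t;\ZZ)=\Lambda\oplus I/I_0.
\end{equation*}
Let $\kappa'$ be the sum of $\kappa$ and a flat K\"ahler form on $T^{*}A$ representing the polarization. It induces the form $E':=E\oplus(-E)$ on $\Lambda'$.

We let $K_{\CC}$ act diagonally on $X'$, by translations on the second factor. The diagonal embedding makes $I$ a primitive \emph{isotropic} sublattice of $\Lambda'$, and we write $I^{\perp}$ for its orthogonal there. The holomorphic moment map is $a\circ f'$ for a map
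\begin{equation*}
a\colon B'\lra\Hom(I,\CC),\qquad a(0)=0.
\end{equation*}
Since $K/K_0$ acts freely on $A$, the stabilizer in $K$ of any point of $X'$ is contained in $K_0$.

The periods of the closed forms $\kappa'(v_{\gamma},\cdot)$ define a homomorphism $\phi\colon\pi'\to\Hom(I,\ZZ)$. Its composition with the surjection $\Lambda'\to\pi'$ is given by $E'$. Hence the image of $\phi$ has finite index, and $\ker\phi$ is the image of $I^{\perp}$.

Let $\wt X\to X'$ be the covering with fundamental group $\ker\phi$. The action of $K_{\CC}$ lifts to $\wt X$ because $I\subset I^{\perp}$. On $\wt X$ there is a real moment map
\begin{equation*}
\mu\colon\wt X\lra\Hom(I,\RR).
\end{equation*}
It is $K$-invariant, because $\kappa'(v_{\gamma},v_{\delta})$ is constant and equal to $E'(\gamma,\delta)=0$. The deck group translates $\mu$ by the elements of the lattice $\phi(\pi')$, so the map $(f',\mu)$ is proper.

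The form $\kappa'$ is the curvature of a line bundle, and $\mu$ lifts the infinitesimal action of $K$ to its pull-back on $\wt X$. After adding a constant to $\mu$, this lift integrates to an action of $K$.

A component of the fixed locus of a non-trivial subtorus is mapped by $\mu$ into an affine hyperplane. By properness, after shrinking $B'$ these hyperplanes form a locally finite family. Choose a rational point $u$ outside them and define
\begin{equation*}
Y:=\mu^{-1}(u)/K,\qquad g\colon Y\lra B'.
\end{equation*}

We recall the properties of K\"ahler reduction, see~\cite{sjamaar}. The set $\wt X^{s}:=K_{\CC}\cdot\mu^{-1}(u)$ is open, and $K_{\CC}$ acts properly on it with finite stabilizers, which lie in $K$. The quotient $\wt X^{s}/K_{\CC}$ is identified with $Y$, which is thus a K\"ahler orbifold. Since $u$ is rational, a multiple of the reduced K\"ahler form is the curvature of a line bundle on $Y$. The map $g$ is proper, hence it is projective after shrinking $B'$.

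\begin{clm}\label{clm:fiber}
The map $g$ is flat with connected fibers, and $\omega_Y\cong\cO_Y$. If $X'_t$ is smooth then $Y_t$ is an abelian variety with $H_1(Y_t;\ZZ)=I^{\perp}/I$.
\end{clm}

\begin{proof}
Let $X'_t$ be smooth. Its preimage in $\wt X$ is $\wt X_t=\Lambda'_{\RR}/I^{\perp}$. As $I$ is isotropic for a K\"ahler form, we have $\Lambda'_{\RR}=I^{\perp}_{\RR}\oplus JI_{\RR}$. Thus $K_{\CC}$ is a closed subgroup of $\wt X_t$, and the quotient is a compact complex torus with lattice $I^{\perp}/I$.

On $\wt X_t$ the map $\mu$ differs by a bounded function from the surjective linear map defined by $E'$. Hence it is surjective, by a degree argument. So $Y_t$ is a non-empty open and compact subset of the torus $\wt X_t/K_{\CC}$, and it is the whole torus.

Every fiber of $g$ is the quotient of an open subset of a fiber of $\wt X\to B'$ by an action with finite stabilizers. Therefore $g$ is equidimensional. It is flat because $Y$ is Cohen-Macaulay, and its fibers are connected because the general one is.

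Lastly, contract the top power of the symplectic form with a basis of the Lie algebra of $K_{\CC}$. This gives an invariant volume form in each orbifold chart of $Y$, and it trivializes $\omega_Y$.
\end{proof}

\begin{clm}\label{clm:hypa}
The algebra $H^{*}(Y_0,\cO_{Y_0})$ is generated in degree $1$.
\end{clm}

\begin{proof}
There are points of $\wt X^{s}$ over $0$, and there the vector fields of a basis of $I_{\CC}$ are linearly independent. Hence $a$ is a submersion near $0$, and $C:=a^{-1}(0)$ is a manifold. The preimage $Z:=g^{-1}(C)$ is the holomorphic symplectic reduction of $\wt X^{s}$ by $K_{\CC}$, so it is a symplectic orbifold. Its dimension is $2\dim C$, and functions pulled back from $C$ Poisson-commute. Thus Lemma~\ref{lmm:generated} applies to $Z\to C$, whose fiber over $0$ is $Y_0$.
\end{proof}

\begin{clm}\label{clm:hypb}
We have $H^1(Y_0;\QQ)=0$.
\end{clm}

\begin{proof}
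After shrinking $B'$ we have $H^1(Y_0;\QQ)=H^1(Y;\QQ)$. The cokernel of $H_1(Y_t;\ZZ)\to H_1(Y;\ZZ)$ is generated by meridians, and each of them has finite order in it. Hence $H^1(Y;\QQ)$ injects into $H^1(Y_t;\QQ)^G$. The representation $(I^{\perp}/I)_{\QQ}$ of $G$ is self-dual, so it suffices to show that it has no non-zero invariant vectors.

Let $x\in I^{\perp}_{\QQ}$ be invariant modulo $I_{\QQ}$, and let $T$ be the monodromy of a meridian. Choose $m>0$ such that $T^m=1+N$ is unipotent. Since $T$ fixes $I$, we have
\begin{equation*}
Nx=m(Tx-x)\in I_{\QQ},
\end{equation*}
and therefore $E'(x,Nx)=0$. For a degeneration of polarized abelian varieties the symmetric form $E'(\cdot,N\cdot)$ is semidefinite. It follows that $Nx=0$, that is, $Tx=x$.

Thus $x$ is $G$-invariant, so $x=(x_1,x_2)$ with $x_1\in I_{\QQ}$ and $x_2\in(I/I_0)_{\QQ}$. The condition $x\in I^{\perp}_{\QQ}$ says that $E(\gamma,x_1)=E(\gamma,x_2)$ for all $\gamma\in I$. Hence $x_2$ is the class of $x_1$, and $x$ lies in the diagonal copy of $I_{\QQ}$.
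\end{proof}

\subsection{Wrapping it up}

We prove Proposition~\ref{prp:red}. By Claims~\ref{clm:fiber}, \ref{clm:hypa} and~\ref{clm:hypb} the morphism $g$ satisfies the hypotheses of Proposition~\ref{prp:dubois}. It remains to construct the character.

The image of $I$ in $\pi'=\pi\oplus I/I_0$ is isomorphic to $I/I_0$ by Claim~\ref{clm:fixed}, so it is torsion-free. The torsion subgroup of $\pi$ lies in $\ker\phi$, and hence it injects into
\begin{equation*}
\Theta:=\ker\phi\,/\,(\text{image of $I$}).
\end{equation*}
Thus $\Theta$ is a non-zero finitely generated abelian group. Choose a non-trivial character $\eta$ of finite order of $\Theta$. It defines an \'etale cyclic cover $\widehat X\to\wt X$, and the action of $K_{\CC}$ lifts to $\widehat X$ because $\eta$ is trivial on $I$.

We show that this cover descends to $Y$. Suppose that $k\in K$ fixes a point $x\in\wt X$ lying over $0$. Then $k\in K_0$. Let $\wt M$ be the component through $x$ of the fixed locus of $k$. On the fibers of $\widehat X$ over $\wt M$, the element $k$ acts by a deck transformation which is locally constant, hence constant.

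Now $\wt M$ covers a component $M$ of the fixed locus of $k$ in $X'$. The set $M$ is $K_0$-invariant and meets $X_0\times A$, and $K_0$ acts trivially on $A$. By Claim~\ref{clm:fixed} it contains a point fixed by $K_0$. The group $K_0$ is connected, so it fixes every point of $\widehat X$ over that point. Therefore $k$ acts trivially on the fiber of $\widehat X$ over $x$.

It follows that, after shrinking $B'$, the cover descends to an \'etale cover of $Y$. So $\eta$ defines a character of $\pi_1(Y)$. Its restriction to a general fiber is the composition
\begin{equation*}
I^{\perp}/I\lra\Theta\overset{\eta}{\lra}\CC^{\times}.
\end{equation*}
The first map is surjective, so the composition is non-trivial. This proves Proposition~\ref{prp:red}, and with it Theorem~\ref{thm:main}. \qed

\begin{rmk}
Theorem~\ref{thm:main} fails if multiple divisors are allowed. Let $E_1,E_2$ be elliptic curves. Divide $T^{*}E_1\times T^{*}E_2$ by the involution which acts as $-1$ on the first factor and as translation by a point of order $2$ on the second. The quotient has a Lagrangian fibration over $(\CC/\pm1)\times\CC$. The fibers over $\{0\}\times\CC$ are double bielliptic surfaces, and their first homology has torsion.
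\end{rmk}

\section{Vanishing cycles and line bundles}\label{sec:cor}

\subsection{Proof of Corollary~\ref{crl:van}}

We keep the notation of Subsection~\ref{subsec:setup}, with $b=0$. Let $d$ be a smooth point of $D$. The local monodromy at $d$ is generated by one meridian $T$. By Lemma~\ref{lmm:basic} and Theorem~\ref{thm:main}, applied at $d$, the group $\pi_1(X_d)$ is a torsion-free quotient of $\Lambda/(T-1)\Lambda$ of the same rank. Hence
\begin{equation}\label{codimuno}
\ker(\Lambda\to\pi_1(X_d))=\Lambda\cap(T-1)\Lambda_{\QQ}.
\end{equation}
In particular $V_b$ is contained in the kernel of $\Lambda\to\pi$.

Conversely let $\chi\colon\Lambda\to\QQ/\ZZ$ vanish on $V_b$. Let $B^{*}$ be the complement in $B$ of the singular locus of $D$. The character $\chi$ is $G$-invariant, and by~\eqref{codimuno} it defines a section of $R^1f_{*}(\QQ/\ZZ)$ over $B^{*}$.

The complement of $B^{*}$ has real codimension at least $4$ in a ball, so $H^2(B^{*};\QQ/\ZZ)=0$. By the Leray spectral sequence $\chi$ comes from $H^1(f^{-1}B^{*};\QQ/\ZZ)$. This group equals $H^1(X;\QQ/\ZZ)$, because $X$ is smooth and $f$ is flat. Thus $\chi$ factors through $\pi$. This proves that $\pi=\Lambda/V_b$, and $V_b$ is primitive by Theorem~\ref{thm:main}. \qed

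\subsection{Proof of Corollary~\ref{crl:pic}}

By Theorem~\ref{thm:main} the group $H^2(X_b;\ZZ)$ is torsion-free. A numerically trivial line bundle has torsion first Chern class, which therefore vanishes. So the bundle lies in the image $\Pic^0(X_b)$ of $H^1(X_b,\cO_{X_b})$.

By~(M) the sheaves $R^if_{*}\cO_X$ are locally free and commute with base change. Hamiltonian flows act trivially on $R^1f_{*}\cO_X$, since they do so over the smooth fibers. Hence they act trivially on $\Pic^0(X_b)$, and $\alpha\mapsto\tau_{\alpha}^{*}L\otimes L^{-1}$ is a homomorphism $T^{*}_bB\to\Pic^0(X_b)$. Up to a non-zero constant its differential is the isomorphism of~(M). Therefore it is surjective. \qed

\section{Two applications}\label{sec:appl}

\subsection{Prym systems}

We prove the first statement of Theorem~\ref{thm:prym}. For a general $C\in|H|$ the homology of the Prym variety is
\begin{equation*}
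\Lambda=\ker\bigl(\rho_{*}\colon H_1(\rho^{-1}C;\ZZ)\to H_1(C;\ZZ)\bigr),
\end{equation*}
and every torsor has the same local system. Let $C_b\in|H|$ have two inert components. By Corollary~\ref{crl:van} it suffices to show that $\Lambda/V_b$ has torsion.

Let $R\subset W$ be the branch curve, which may be empty, and let $\cL$ be the cokernel of $\ZZ_W\to\rho_{*}\ZZ_S$. It is the extension by zero of a rank-one local system on $W\setminus R$. Put $\cM:=\cL\otimes\QQ/\ZZ$. For every curve $C\subset W$ we have an exact sequence
\begin{equation}\label{bockstein}
0\lra H^1(C,\cL)\otimes\QQ/\ZZ\lra H^1(C,\cM)\overset{\beta}{\lra}H^2(C,\cL)_{\rm tors}\lra 0.
\end{equation}
The group $H^2(C,\cL)$ is a direct sum over the components of $C$ not contained in $R$. Each summand is generated by the class of a general point. It is $\ZZ/2$ for an inert component and $\ZZ$ otherwise. For a general $C\in|H|$ we have $H^1(C,\cL)=H^1(\rho^{-1}C)/\rho^{*}H^1(C)$, so the first term of~\eqref{bockstein} is $\Hom(\Lambda,\QQ/\ZZ)$.

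\begin{clm}\label{clm:integral}
Outside a subset of codimension $2$, the curves in $|H|$ are reduced, irreducible and not contained in $R$.
\end{clm}

\begin{proof}
A general singular member has exactly one node. If it were reducible, its vanishing cycle would be homologous to zero. The vanishing cycles are conjugate up to sign, and they span $H_1(C;\QQ)$ because $b_1(W)=0$. So $C$ would be rational, against our hypothesis. Finally, only finitely many members are supported in $R$.
\end{proof}

Let $U\subset|H|$ be a small ball around $b$, let $\cC\subset W\times U$ be the universal curve, and let $t\in U$ be general. We denote the pull-backs of $\cL$ and $\cM$ to $\cC$ by the same letters. Their cohomology groups on $\cC$ and on $C_b$ coincide. The double cover $\wt\cC\subset S\times U$ is smooth, being open in a projective bundle over $S$.

\begin{clm}\label{clm:inject}
The restriction map $H^1(\cC,\cM)\to H^1(C_t,\cM)$ is injective.
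\end{clm}

\begin{proof}
Let $\cR\subset\wt\cC$ be the ramification divisor. An $\cM$-torsor on $\cC$ amounts to the following data: a $\QQ/\ZZ$-torsor on $\wt\cC$, an involution of it covering $\iota$ and compatible with $-1$ on $\QQ/\ZZ$, and an invariant section over $\cR$. It is trivial exactly when that section extends to an invariant global section.

Suppose that such a section exists over $\wt C_t$. By Claim~\ref{clm:integral} the map $\wt\cC\to U$ has no multiple divisors, so $\pi_1(\wt C_t)\to\pi_1(\wt\cC)$ is surjective, as in Lemma~\ref{lmm:basic}. Hence the section extends to $\wt\cC$, and the extension is invariant by connectedness. Each connected component of $\cR$ is proper and generically finite over $U$, so it meets $\wt C_t$. Thus the extension agrees with the given section over $\cR$.
\end{proof}

By hypothesis $H^2(C_b,\cL)_{\rm tors}$ has at least four elements, while $H^2(C_t,\cL)=\ZZ/2$. By~\eqref{bockstein} there is therefore a class $\theta\in H^1(\cC,\cM)$ with
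\begin{equation*}
\beta(\theta)\neq0,\qquad \beta(\theta)|_{C_t}=0.
\end{equation*}
The restriction $\theta_t$ of $\theta$ to $C_t$ is then a character of $\Lambda$.

We check that $\theta_t$ vanishes on $V_b$. Let $d\in U$ be a general point of a branch of the discriminant, and let $T$ be the monodromy around it. By Claim~\ref{clm:integral} the specialization map $H^2(C_d,\cL)_{\rm tors}\to H^2(C_t,\cL)$ is injective. Hence $\beta(\theta)$ vanishes on $C_d$, and $\theta|_{C_d}$ lifts to $H^1(C_d,\cL\otimes\QQ)$. So $\theta_t$ lifts to a $T$-invariant homomorphism $\Lambda\to\QQ$, and it vanishes on $\Lambda\cap(T-1)\Lambda_{\QQ}$.

Suppose now that $\Lambda/V_b$ is torsion-free. Then $\theta_t$ lifts to a homomorphism $\Lambda/V_b\to\QQ$, which is invariant under the whole local monodromy. By the local invariant cycle theorem for $\wt\cC\to U$, this lift comes from $H^1(\cC,\cL\otimes\QQ)$. Subtract its image from $\theta$. This does not change $\beta(\theta)$, and it gives $\theta_t=0$. That contradicts Claim~\ref{clm:inject}, and the first statement of Theorem~\ref{thm:prym} is proved.

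\subsection{Existence of reducible curves}

We prove the second statement of Theorem~\ref{thm:prym}. Assume that $\iota$ acts trivially on $\Pic(S)$.

Let $Z\subset W$ be an irreducible curve which is not inert. Then $\rho^{*}Z=Z'+\iota Z'\sim 2Z'$ for an irreducible curve $Z'$ with $\rho_{*}Z'=Z$. If $Z^2>0$ then $|Z'|$ has no base points, and hence neither does $|Z|$. By Bertini's theorem on $S$ the general member of $|Z|$ is inert. Thus
\begin{equation}\label{moves}
\text{an irreducible curve of positive square is linearly equivalent to an inert curve.}
\end{equation}

\vskip 2mm\noindent
\fbox{$W$ is a del Pezzo surface} The branch curve is ample. If $Z$ is not inert then $Z'$ meets the ramification curve. So either $Z=R$, or $Z'$ and $\iota Z'$ are distinct curves which meet. In both cases $Z^2>0$, and by~\eqref{moves} every irreducible curve is linearly equivalent to an inert one.

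The monoid of effective classes is generated by smooth rational curves, together with $-K_W$ if $K_W^2=1$, see~\cite{bp}. The class $H$ is very ample of positive genus, so it is not a generator. Hence it is a sum of at least two inert curves. If these all coincide then that curve has positive square and moves, and we may choose them distinct.

\vskip 2mm\noindent
\fbox{$W$ is an Enriques surface} Here $\Pic(S)=\rho^{*}\Pic(W)$. So $W$ contains no $(-2)$-curve, and a curve which is not inert is numerically divisible by $2$. In particular the half-fibers of elliptic pencils are inert.

By~\cite{cd} there is a half-fiber $P$ with $(H\cdot P)^2\le H^2$. Since $H$ is very ample we have $H^2>4$. Thus $H-P$ has positive square and positive degree, and it is effective. It has a component $Z$ with $Z\cdot P>0$. If $Z$ is not inert, then either~\eqref{moves} applies to it, or $Z\sim 2P'$ for a half-fiber $P'$. In every case we get a member of $|H|$ containing $P$ and a second inert curve. \qed

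\subsection{Covers of Beauville-Mukai systems}

We prove Theorem~\ref{thm:nodal}. Let $\Lambda_0:=H_1(C;\ZZ)$, $\Lambda:=\Lambda(\cK')$ and $Q:=\Hom(\cK',\ZZ/2)$. The link of a node $p$ has fundamental group $\ZZ/2$; let $q_p\in Q$ be the image of its generator. The elements $q_p$ generate $Q$, because $S$ is simply connected. Let $N$ be the set of nodes with $q_p\neq0$. A \emph{relation} is a subset $w\subset N$ with $\sum_{p\in w}q_p=0$. We identify subsets of $N$ with vectors in $\FF_2^N$.

The discriminant in $(\PP^n)^{\vee}$ consists of the dual hypersurface of $S$ and of one hyperplane for each node. Over a general point of any component the hyperplane section has a single ordinary double point. Hence, for a meridian $T$, the space $(T-1)\Lambda_{\QQ}$ is spanned by the class $\gamma$ of a simple closed curve, which is either primitive in $\Lambda_0$ or zero. For the dual hypersurface this curve bounds a disc in $S^{\circ}$. For the hyperplane of a node $p$ it generates the local fundamental group at $p$. In particular $\Lambda_0/\Lambda=Q$.

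Let
\begin{equation*}
c\colon\Cl(S)\lra\FF_2^N
\end{equation*}
send a Weil divisor to the set of points of $N$ at which it is not Cartier.

\begin{clm}\label{clm:relations}
Under the hypotheses of Theorem~\ref{thm:nodal}, every relation with at most $n$ elements lies in the image of $c$.
\end{clm}

\begin{proof}
Such a relation is contained in a hyperplane section $C_b$. Let $N_b:=N\cap C_b$, and let $P\subset\FF_2^{N_b}$ be spanned by the vectors $c(Z)$, where $Z$ runs through the components of $C_b$. It suffices to show that a homomorphism $e\colon\FF_2^{N_b}\to\QQ/\ZZ$ which vanishes on $P$ vanishes on every relation contained in $N_b$.

Let $\cN\subset S$ be a regular neighborhood of $C_b$, and let $\cN^{\circ}$ be obtained from it by removing small cones around the nodes. The homology sequence of $\cN^{\circ}$ relative to the links of the nodes reads
\begin{equation*}
H_2(C_b;\ZZ)\lra\bigoplus_{p\in C_b\cap\,{\rm sing}\,S}\ZZ/2\lra H_1(\cN^{\circ};\ZZ).
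\end{equation*}
The first map sends a component of $C_b$ to its classes in the local class groups. Therefore $e$, extended by zero at the nodes outside $N$, is induced by a character of $H_1(\cN^{\circ};\ZZ)$.

The smooth hyperplane sections near $C_b$ lie in the smooth locus of $\cN$, which retracts onto $\cN^{\circ}$. So we obtain a character $\chi$ of $\Lambda_0$. It vanishes on the local vanishing cycles, except that $\chi(\gamma)=e(p)$ if $\gamma$ belongs to a node $p\in N_b$. For such a $\gamma$ we have $\Lambda\cap\QQ\gamma=2\ZZ\gamma$. Hence $\chi$ vanishes on $V_b$.

By Corollary~\ref{crl:van} the group $\Lambda/V_b$ is free. So $\chi|_{\Lambda}$ lifts to a linear form $\ell\colon\Lambda_{\QQ}\to\QQ$ which vanishes on all local vanishing cycles. Then $\chi-\ell$ defines a character of $\Lambda_0/\Lambda=Q$, and its value on $q_p$ is $e(p)$ for every $p\in N_b$. Thus $e$ vanishes on the relations contained in $N_b$.
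\end{proof}

By Nikulin~\cite{nikulin} the surface $S$ has at most $16$ nodes, and a non-empty even set has $8$ or $16$ elements. If there are $16$ nodes then $S$ is a Kummer surface. Let $r:=\dim_{\FF_2}\cK'$. Fourier inversion on $Q$ computes, from the cardinalities of the even sets in $\cK'$, how many times each element occurs among the $q_p$. There are two cases.
\begin{enumerate}
\item[(1)] \emph{All non-empty sets in $\cK'$ have $8$ elements.} Then $r\le4$ and each non-zero element of $Q$ occurs $2^{4-r}$ times. The relations with at most $3$ elements span the space of all relations. Its dimension is $16-2^{4-r}-r\ge7$.
\item[(2)] \emph{Some set in $\cK'$ has $16$ elements.} Then $r\le5$ and the $q_p$ run through an affine hyperplane of $Q$, each element occurring $2^{5-r}$ times. If $r\le4$, the relations with $2$ elements span a space of dimension $16-2^{r-1}\ge8$. If $r=5$, the relations with $4$ elements span the space of all relations, which has dimension $11$.
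\end{enumerate}

The same count applied to $\cK$ gives $\dim\cK\le5$. The torsion subgroup of $\Cl(S)$ is isomorphic to $\cK$, and $\Cl(S)$ has rank one. So the image of $c$ has dimension at most $6$.

Since $n\ge3$, Claim~\ref{clm:relations} excludes Case~(1), and also Case~(2) with $r\le4$. It excludes Case~(2) with $r=5$ if $n\ge4$. Hence $n=3$, the surface $S$ is a quartic with $16$ nodes, and $\cK'=\cK$. \qed

\begin{rmk}\label{rmk:ogsix}
The remaining case does occur. Let $S=A/\pm1$ be a Kummer quartic, and let $\wt C\subset A$ be the \'etale double cover of a smooth plane section $C$. The smooth fibers of the Lagrangian fibration of O'Grady's sixfold are torsors under the kernel of $J(\wt C)\to A$, see~\cite{rap,mrs}. Their homology is the invariant part of $H_1(\wt C;\ZZ)$. Push-forward identifies it with a sublattice of index $2^5$ in $H_1(C;\ZZ)$ which maps to zero in $H_1(S^{\circ};\ZZ)$, hence with $\Lambda(\cK)$. This example escapes Claim~\ref{clm:relations} because its shortest relations have four elements, and four points of $\PP^3$ need not lie in a plane.
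\end{rmk}

\end{document}
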